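\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\calT}{\mathcal{T}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\emul}{\stackrel{{}_\ast}{\asymp}}
\newcommand{\gmul}{\stackrel{{}_\ast}{\succ}}
\newcommand{\lmul}{\stackrel{{}_\ast}{\prec}}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\I}{i}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\rung}{rung}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Limit sets of Teichm\"uller geodesics]
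{Teichm\"uller geodesics with limit sets of maximal dimension and of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a surface of genus $g$ with $p$ punctures, we prove that the largest dimension of the limit set of a Teichm\"uller ray in the Thurston boundary is $3g-4+p$. We also prove that every finite-dimensional continuum is such a limit set once the genus is large. All the examples have minimal, filling vertical foliations.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a connected oriented surface of genus $g$ with $p$ punctures, of complexity $\xi=3g-3+p\geq1$. Attaching Thurston's sphere $\PMF(S)$ of projective measured foliations turns the Teichm\"uller space $\calT(S)$ into a closed ball \cite{FLP}. This compactification is defined by hyperbolic lengths, whereas Teichm\"uller geodesics are described by flat metrics, and a geodesic ray need not converge in it. The accumulation points of a ray in $\PMF(S)$ form its \emph{limit set}.

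Masur \cite{Mas} proved that a ray converges if its vertical foliation is uniquely ergodic or is a weighted multicurve. Lenzhen \cite{Len} found a ray in genus two that accumulates on an interval. Intervals were then obtained for minimal foliations by Leininger, Lenzhen and Rafi \cite{LLR} and by Chaika, Masur and Wolf \cite{CMW}. Brock, Leininger, Modami and Rafi \cite{BLMR} treated minimal foliations with as many as $3g-3$ ergodic measures; their limit sets are circles in the $1$-skeleton of the simplex of measures. Answering a question of Masur, Lenzhen, Modami and Rafi \cite{LMR} obtained a simplex of dimension $g-1$ in genus $g$, using a foliation that is not minimal. To our knowledge this has remained the largest known dimension (compare the introduction of \cite{Len25}), and no dimension above one was known for a minimal foliation.

We find the exact range of dimensions on every surface. A measured foliation is \emph{arational} if it is minimal and filling, that is, if it has positive intersection number with every curve.

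\begin{theorem}\label{Thm:dim}
The limit set of a Teichm\"uller ray in $\calT(S)$ has dimension at most $3g-4+p$. Every dimension from $0$ to $3g-4+p$ is attained by a ray with arational vertical foliation.
\end{theorem}

We also determine which spaces occur when the surface is allowed to vary. A \emph{continuum} is a nonempty compact connected metrizable space.

\begin{theorem}\label{Thm:top}
A topological space is homeomorphic to the limit set of a Teichm\"uller ray, for some surface $S$, if and only if it is a finite-dimensional continuum.
\end{theorem}

Thus all closed connected manifolds, the Menger sponge, the solenoids and the pseudo-arc are limit sets. In particular a limit set need not be locally connected or path connected. The closest earlier result that we know concerns a different compactification. Mousley \cite{Mou} realized the closure of any path in a triangle as a limit set in the hierarchically hyperbolic boundary.

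The two theorems come from two independent constructions. For Theorem~\ref{Thm:dim} we take $d+1$ curves of a pants decomposition and form the closure of their mapping class group orbit in the space of $(d+1)$-tuples of measured foliations. A generic tuple in this closure has the following property.

\begin{theorem}\label{Thm:simplex}
For every $0\leq d\leq\xi-1$ there is an arational foliation on $S$ with exactly $d+1$ ergodic measures $\mu_1,\dots,\mu_{d+1}$, up to scale, such that every Teichm\"uller ray whose vertical foliation is one of the $\mu_i$ has as its limit set the entire simplex spanned by $\mu_1,\dots,\mu_{d+1}$.
\end{theorem}

For Theorem~\ref{Thm:top} we glue $g$ tori along slits, as in \cite{Len,LMR}, but the slits now change infinitely often along the ray. A continued fraction with matrix coefficients keeps the tori nearly similar to one another at all times, while it slowly moves area between them. The distribution of area determines the position of the ray near the boundary, and we can steer it.

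\begin{theorem}\label{Thm:K}
Let $K\subset\RR^d$ be a continuum, $d\geq1$, and let $S$ be closed of genus $g\geq2d+1$. There is a Teichm\"uller ray in $\calT(S)$ with arational vertical foliation whose limit set, as a subset of the simplex of measures, is projectively equivalent to $K$.
\end{theorem}

So the least genus in which all continua of $\RR^d$ occur lies between $(d+4)/3$ and $2d+1$. We do not determine it exactly.

Several ingredients have earlier sources. Building many ergodic measures from pants decompositions, one curve at a time, is due to Gabai \cite{Gab} and was developed in \cite{LLR,BLMR}. Lemma~\ref{Lem:heights} is a version of Masur's computation in \cite{Mas} in which the heights of the cylinders vary independently. Tori of equal shape with changing slits appear in the convergent examples of \cite{CMW}. We keep track of Dehn twists as Penner does in \cite{Pen}.

\section{Background}

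\subsection*{Notation}
For positive quantities, $x\sim y$ means $x/y\to1$. We write $x\lmul y$ if $x\leq Cy$ for a constant $C$ independent of the time and of the running indices, and $x\emul y$ if $x\lmul y\lmul x$. A \emph{curve} is an essential, non-peripheral simple closed curve, usually taken up to isotopy.

\subsection{Measured foliations}
Let $\MF=\MF(S)$ be the space of nonzero measured foliations, identified with compactly supported measured laminations. It is locally compact, and the intersection number $\I$ is continuous on it. We regard $\mu\in\MF$ as the function $\I(\mu,\cdot)$ on curves; see \cite{FLP}. If $\mu_1,\dots,\mu_m$ have pairwise zero intersection, their nonzero nonnegative combinations lie in $\MF$. We write $\Delta(\mu_1,\dots,\mu_m)$ for the set of projective classes of these combinations. Put
\[
Z(\nu)=\{[\mu]\in\PMF:\I(\mu,\nu)=0\}.
\]
If $\nu$ gives positive weight to each curve of a pants decomposition $(\beta_1,\dots,\beta_\xi)$, then $Z(\nu)=\Delta(\beta_1,\dots,\beta_\xi)$.

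The projective transverse measures on the support of any $\nu\in\MF$ form a simplex with at most $\xi$ vertices, the ergodic measures (see \cite{Lev,LM} and \cite[\S1]{BLMR}). If $\nu$ is arational, this simplex is $Z(\nu)$.

Let $D_\alpha$ be the Dehn twist about $\alpha$. If $\alpha,\alpha'$ are disjoint curves and $r\geq0$, then by \cite[Proposition 3.4]{FM}
\begin{equation}\label{Eq:twist}
\tfrac1n\,D_\alpha^nD_{\alpha'}^{\lfloor rn\rfloor}(\beta)\longrightarrow \I(\beta,\alpha)\,\alpha+r\I(\beta,\alpha')\,\alpha'
\end{equation}
for every curve $\beta$, as functions on curves.

\subsection{Teichm\"uller theory}
A nonzero integrable holomorphic quadratic differential $\phi$ on $X\in\calT(S)$ has a vertical foliation $\nu$ and a horizontal foliation $\eta$. We call its zeros and the punctures its \emph{singularities}. We use two parametrizations of the space of these differentials \cite{HM,GM}. The map $\phi\mapsto(X,\nu)$ is a homeomorphism onto $\calT(S)\times\MF$. The map $\phi\mapsto(\nu,\eta)$ is a homeomorphism onto the set of pairs satisfying
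\begin{equation}\label{Eq:fill}
\I(\nu,\mu)+\I(\eta,\mu)>0\quad\text{for all }\mu\in\MF.
\end{equation}
Write $X=X(\nu,\eta)$. The Teichm\"uller ray from $X$ with vertical foliation $\nu$ is
\[
\br_{X,\nu}(t)=X(e^t\nu,e^{-t}\eta)=X(e^{2t}\nu,\eta),\qquad t\geq0.
\]
It depends only on $X$ and $[\nu]$, and does so continuously. In flat charts it multiplies horizontal coordinates by $e^t$ and vertical ones by $e^{-t}$. When a ray is fixed, we write $X_t$ for its points and $\Hyp_t$, $\Ext_t$ for hyperbolic and extremal length on $X_t$.

\subsection*{Estimates for hyperbolic length}
The Schwarz lemma gives the first three of the following standard facts about the hyperbolic metric $\rho_X$.
\begin{enumerate}[(H1)]
\item If $x$ is the center of a conformally immersed Euclidean disc of radius $r$, then $\rho_X\leq 2|dz|/r$ at $x$.
\item In a flat cylinder of circumference $c$ and height $h$, we have $\rho_X\leq\pi|dz|/(h\sin(\pi y/h))$ at height $y$. So the central circle has length at most $\pi c/h$, and a perpendicular segment from height $y$ to height $h-y$ has length at most $2\log(h/y)$.
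\item If a domain $Y\subset X$ contains the hyperbolic ball of radius $R$ about $x$, then $\tanh(R/2)\rho_Y\leq\rho_X\leq\rho_Y$ at $x$.
\item A simple closed geodesic of length $\ell$ has a collar of total width $2\log\coth(\ell/4)\geq2\log(4/\ell)$. Collars of disjoint geodesics and standard cusp neighborhoods are pairwise disjoint \cite[Chapter 4]{Bus}.
\item A $K$-quasiconformal homeomorphism changes hyperbolic lengths \cite{Wol} and extremal lengths by a factor of at most $K$. Moreover $\Hyp^2\leq2\pi|\chi(S)|\Ext$, and for curves $\frac1\pi\Hyp\leq\Ext\leq\frac12\Hyp\, e^{\Hyp/2}$ \cite{Mskt}.
\end{enumerate}

On a once-punctured hyperbolic torus, each nonzero integral homology class is a multiple of a unique oriented simple closed geodesic. By McShane and Rivin \cite{MR}, the length of this multicurve extends to a norm on real homology.

\subsection*{Thurston boundary}
A sequence $X_k$ converges to $[\mu]$ if and only if $s_k\Hyp_{X_k}\to\I(\mu,\cdot)$ on curves for some $s_k\to0$. The convergence then holds on all of $\MF$ \cite{FLP,Bon}. The limit set $\Lambda$ of a ray is a nested intersection of continua, namely the closures of its tails, and so it is a continuum. If $\nu$ is the vertical foliation, then $\Ext_t(\nu)=e^{-2t}\Ext_0(\nu)$. Hence $\Hyp_t(\nu)\to0$, which gives the well-known inclusion
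\begin{equation}\label{Eq:Z}
\Lambda\subset Z(\nu).
\end{equation}

\section{Rays that accumulate on a whole simplex}

This section proves Theorems~\ref{Thm:simplex} and \ref{Thm:dim}. In \S\ref{ss:pants} we define a space of tuples of foliations and describe how to move in it. In \S\ref{ss:heights} we show that a ray directed by a pants decomposition with very unequal weights passes close to a prescribed point of its simplex. In \S\ref{ss:baire} a Baire category argument combines infinitely many such passages.

\subsection{Setup of pants decompositions}\label{ss:pants}
Fix a pants decomposition $P=(\alpha_1,\dots,\alpha_\xi)$. Call $i\neq j$ \emph{adjacent} if $\alpha_i$ and $\alpha_j$ lie on the boundary of a common pair of pants. The resulting graph is connected, so we may number the curves so that each $j\geq2$ is adjacent to some $j^*<j$. A \emph{translate} is the image $\beta=(\beta_1,\dots,\beta_\xi)$ of $P$ under a mapping class. For $1\leq m\leq\xi$, let $\calP_m$ be the closure in $\MF^m$ of
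\[
\{(c_1\beta_1,\dots,c_m\beta_m):\ \beta\text{ a translate},\ c_i>0\}.
\]
This is a locally compact space, hence a Baire space. The entries of each of its points have pairwise zero intersection. Forgetting the last entries maps $\calP_\xi$ continuously to $\calP_m$.

\begin{lemma}\label{Lem:moves}
\begin{enumerate}[(a)]
\item Any one curve of a translate can be replaced by a curve that is arbitrarily long, and arbitrarily close to it in $\PMF$, so that the result is again a translate.
\item If $i$ and $j$ are adjacent and $s>0$, then replacing the entry $\mu_i$ by $\mu_i+s\mu_j$ maps $\calP_\xi$ into itself.
\end{enumerate}
\end{lemma}

\begin{proof}
By equivariance, scaling and continuity it suffices to treat $P$. Let $W_j$ be the component of $S\smallsetminus\bigcup_{k\neq j}\alpha_k$ that contains $\alpha_j$. It has complexity one, so any two distinct curves in it intersect and fill it. Choose a mapping class $f$ supported in $W_j$ with $\alpha_j':=f\alpha_j\neq\alpha_j$. By \eqref{Eq:twist}, the translates $D_{\alpha_j}^nfP$ prove (a).

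For (b), note that $fW_i$ contains $\alpha_i$ and has $\alpha_j'$ as a boundary curve. Choose $f'$ supported in $fW_i$ with $\alpha_i':=f'\alpha_i\neq\alpha_i$. The translate $f'fP$ has $\alpha_i',\alpha_j'$ in places $i,j$ and agrees with $P$ elsewhere. Since $\alpha_j$ crosses $\alpha_j'$, it meets $fW_i$ essentially. It is disjoint from $\alpha_i$, so it crosses $\alpha_i'$.

Apply $D_{\alpha_i}^nD_{\alpha_j}^{\lfloor rn\rfloor}$ to $f'fP$ and divide the entries $i$ and $j$ by $n$. By \eqref{Eq:twist} they converge to
\[
\I(\alpha_i',\alpha_i)\,\alpha_i+r\I(\alpha_i',\alpha_j)\,\alpha_j
\qquad\text{and}\qquad r\I(\alpha_j',\alpha_j)\,\alpha_j,
\]
and the other entries do not move. All three intersection numbers are positive. A suitable $r>0$ and a rescaling now give (b).
\end{proof}

Given a translate $\beta$ and positive numbers $s=(s_2,\dots,s_\xi)$, start from $\beta$ and replace $\mu_{j^*}$ by $\mu_{j^*}+s_j\mu_j$ for $j=\xi,\xi-1,\dots,2$ in turn. We obtain a point $\beta(s)\in\calP_\xi$ that tends to $\beta$ as $s\to0$. Its first entry is
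\begin{equation}\label{Eq:first}
\sum_{j=1}^\xi c_j\beta_j,\qquad\text{where } c_1=1\text{ and } c_j=s_jc_{j^*}>0.
\end{equation}

\subsection{Length estimates}\label{ss:heights}

\begin{lemma}\label{Lem:heights}
Let $\beta$ be a pants decomposition, $\gamma$ a curve, and $\mathcal K\subset\MF$ a compact set of foliations that have positive intersection with every $\beta_j$. There is $C$ such that, for all $\eta\in\mathcal K$ and all $h_1,\dots,h_\xi\geq2$, the surface $X=X(\sum h_j\beta_j,\eta)$ satisfies
\[
\Big|\Hyp_X(\gamma)-2\sum_j\I(\gamma,\beta_j)\log h_j\Big|\leq C.
\]
\end{lemma}

\begin{proof}
The pair $(\sum h_j\beta_j,\eta)$ satisfies \eqref{Eq:fill}. Its flat surface is a union of cylinders with cores $\beta_j$, heights $h_j$ and circumferences $\I(\eta,\beta_j)$. By (H2) we have $\Hyp_X(\beta_j)\lmul1/h_j$, and (H4) gives the lower bound for $\Hyp_X(\gamma)$.

Let $\phi_\eta$ be the differential for which all $h_j=2$. On it, choose a smooth representative of $\gamma$ that avoids the singularities and crosses the central circle of the $j$-th cylinder transversally, exactly $\I(\gamma,\beta_j)$ times. The differential and its central circles vary continuously with $\eta$, so such a choice persists for nearby $\eta$. By compactness there is $C'$ such that, for every $\eta\in\mathcal K$, some such representative has flat length at most $C'$ and stays at distance at least $1/C'$ from the singularities.

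Cut $\phi_\eta$ along the central circles and insert cylinders of heights $h_j-2$ without twisting. The horizontal foliation is unchanged, so the result is $X$. Extend the representative across the new cylinders by horizontal segments. Distances to the singularities have not decreased, so by (H1) the old part has hyperbolic length at most $2C'^2$. By (H2) each new segment in the $j$-th cylinder has length at most $2\log h_j$.
\end{proof}

\begin{corollary}\label{Cor:pass}
Let $\beta$ be a pants decomposition, let $1=x_1>x_2>\dots>x_\xi>0$, and put $\nu_t=\sum_je^{2(x_j-1)t}\beta_j$. Then
\[
\br_{X,\nu_t}(t)\longrightarrow\Big[\sum_jx_j\beta_j\Big]\qquad(t\to\infty),
\]
uniformly for $X$ in any compact set $\calX\subset\calT(S)$.
\end{corollary}

\begin{proof}
The set $\{\nu_t:t\geq0\}\cup\{\beta_1\}$ is compact in $\MF$. So the differentials over $\calX$ with these vertical foliations have horizontal foliations in a compact set $\mathcal K$. By \eqref{Eq:fill}, each of these horizontal foliations crosses every $\beta_j$. Now $\br_{X,\nu_t}(t)=X(\sum e^{2x_jt}\beta_j,\eta)$ for some $\eta\in\mathcal K$. By Lemma~\ref{Lem:heights}, any curve $\gamma$ has length $4t\sum x_j\I(\gamma,\beta_j)+O(1)$ on this surface, uniformly in $X$.
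\end{proof}

\subsection{The limit set}\label{ss:baire}
Fix a metric $\dist$ on the ball $\calT(S)\cup\PMF$, and write $|\mu|$ for length in a fixed hyperbolic metric. For $\bmu=(\mu_1,\dots,\mu_m)\in\calP_m$ and $y\in\RR_{>0}^m$, put $y\cdot\bmu=[\sum y_i\mu_i/|\mu_i|]$.

\begin{lemma}\label{Lem:generic}
Let $\gamma$ be a curve, $\epsilon>0$, $y\in\RR_{>0}^m$, and let $\calX\subset\calT(S)$ be compact. Each of the following conditions defines an open dense subset of $\calP_m$.
\begin{enumerate}[(i)]
\item The functions $\mu_1,\dots,\mu_m$ are linearly independent.
\item $\I(\mu_1,\gamma)>0$.
\item $Z(\mu_1)$ lies in the open $\epsilon$-neighborhood of $\Delta(\bmu)$.
\item For some $t>1/\epsilon$ we have $\dist(\br_{X,\mu_1}(t),y\cdot\bmu)<\epsilon$ for all $X\in\calX$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conditions (i), (ii) and (iv) are open by continuity. Condition (iii) is open because $\Delta(\bmu)$ is continuous in the Hausdorff metric and $Z(\mu_1)$ is upper semicontinuous, by continuity of $\I$ and compactness of $\PMF$.

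The conditions are unaffected by rescaling the entries. For density it is therefore enough to approximate $(\beta_1,\dots,\beta_m)$ projectively, where $\beta$ is a translate. This tuple itself satisfies (i).

For (ii), Lemma~\ref{Lem:moves}(a) lets us assume that $\gamma$ is none of the $\beta_j$. Then $\gamma$ crosses one of them, and $\beta(s)$ satisfies (ii) for all $s$ by \eqref{Eq:first}.

For (iii), divide $\mu_j+s\mu_{j^*}$ by $s$ and let $s\to\infty$ in Lemma~\ref{Lem:moves}(b). This shows that replacing $\mu_j$ by $\mu_{j^*}$ preserves $\calP_\xi$. Doing so for $j=m+1,\dots,\xi$, we find a point of $\calP_\xi$ that begins with $\beta_1,\dots,\beta_m$ and whose other entries repeat these curves. Approximate it projectively by a translate $\beta'$. Both $\Delta(\beta'_1,\dots,\beta'_m)$ and $\Delta(\beta'_1,\dots,\beta'_\xi)$ are then as close as we like to $\Delta(\beta_1,\dots,\beta_m)$. The first entry $\mu_1$ of $\beta'(s)$ has $Z(\mu_1)=\Delta(\beta'_1,\dots,\beta'_\xi)$. So for small $s$ the first $m$ entries of $\beta'(s)$ satisfy (iii).

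For (iv), apply Lemma~\ref{Lem:moves}(a) to $\beta_2,\dots,\beta_m$ in turn to arrange that the numbers $x_i=y_i/|\beta_i|$, $i\leq m$, are strictly decreasing. Scale $y$ so that $x_1=1$. Continue the sequence by $x_m>x_{m+1}>\dots>x_\xi>0$, with the new terms so small that $[\sum x_j\beta_j]$ is within $\epsilon/2$ of $y\cdot(\beta_1,\dots,\beta_m)$. Put $s_j=e^{2(x_j-x_{j^*})t}$. As $t\to\infty$ we have $s\to0$, hence $\beta(s)\to\beta$. By \eqref{Eq:first} the first entry of $\beta(s)$ is the foliation $\nu_t$ of Corollary~\ref{Cor:pass}. So for large $t$ the first $m$ entries of $\beta(s)$ satisfy (iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:simplex}]
Let $m=d+1$. The adjacency graph on $\{1,\dots,m\}$ is connected. These indices can therefore be renumbered to start with any given $i\leq m$, keeping the existence of $j^*<j$. This only permutes the coordinates of $\calP_m$, so Lemma~\ref{Lem:generic} also holds with $\mu_i$ in place of $\mu_1$.

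By Baire's theorem, some $\bmu\in\calP_m$ satisfies (i)--(iv) for all $i\leq m$, all curves $\gamma$, all rational $\epsilon$ and $y$, and all $\calX$ in a countable exhaustion of $\calT(S)$. By (ii) each $\mu_i$ is arational. By (iii) we have $Z(\mu_i)=\Delta(\bmu)$. By (i) this simplex has the $m$ vertices $[\mu_1],\dots,[\mu_m]$, which are thus the ergodic measures. By (iv), the limit set of $\br_{X,\mu_i}$ contains $y\cdot\bmu$ for every $y\in\QQ_{>0}^m$. It is closed and satisfies \eqref{Eq:Z}, so it equals $\Delta(\bmu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:dim}]
Only the upper bound remains. For arational foliations it is immediate from \eqref{Eq:Z}. Consider an arbitrary ray, with vertical foliation $\nu$.

We first recall why $\Hyp_t(\gamma)$ is bounded when $\I(\gamma,\nu)=0$. Let $G\subset X_0$ consist of all vertical saddle connections and a short initial segment of every other vertical separatrix. Let $U$ be the union of the horizontal segments of a small fixed length that issue from $G$. The flat geodesic of $\gamma$ is vertical, so $\gamma$ can be homotoped into the interior of $U$. Contract each horizontal segment towards $G$ by the factor $e^{-2t}$, and then apply the Teichm\"uller map $X_0\to X_t$. The composition is a conformal embedding of the interior of $U$ in $X_t$ that respects the markings. The Schwarz lemma now bounds $\Hyp_t(\gamma)$ independently of $t$.

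Consequently a limit point $[\mu]$ has zero intersection with $\nu$ and with every curve disjoint from $\nu$. Let $\lambda$ be the support of $\nu$ together with the boundary curves of the subsurfaces filled by its minimal components. Then $\mu$ does not cross $\lambda$. A component of $\mu$ not contained in $\lambda$ would lie non-peripherally in a subsurface disjoint from $\nu$, and some curve in that subsurface would cross it. So $\mu$ is supported in $\lambda$. The limit set therefore lies in the simplex of measures on $\lambda$, which has dimension at most $\xi-1$.
\end{proof}

\section{Rays with a prescribed limit set}

We now prove Theorems~\ref{Thm:K} and \ref{Thm:top}. Fix $K\subset\RR^d$ and a closed surface $S$ of genus $g\geq2d+1$. In \S\ref{ss:matrix} we encode $K$ in a three-term recurrence, and in \S\ref{ss:surface} we build a translation surface from two of its solutions. In \S\ref{ss:lengths} we find the lengths of $2g$ test curves at all large times, and in \S\ref{ss:limit} we read off the limit set.

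\subsection{Setup of a matrix continued fraction}\label{ss:matrix}
After an affine change of coordinates, $K\subset(1,\sqrt2)^d$. The map
\[
\Psi(\theta)=(\cos\theta^b+\sin\theta^b)_{b=1}^d
\]
is a homeomorphism from $(0,\pi/4)^d$ onto this cube. Choose points $\theta_k$, $k\geq1$, in the convex hull of $\Psi^{-1}(K)$, whose set of accumulation points is $\Psi^{-1}(K)$ and which satisfy
\begin{equation}\label{Eq:squares}
\sum_k|\theta_{k+1}-\theta_k|^2<\infty.
\end{equation}
To do so, fix a point of $\Psi^{-1}(K)$. By connectedness, for each $j$ there is a polygonal loop based there, with edges shorter than $1/j$, whose vertices form a $1/j$-dense subset of $\Psi^{-1}(K)$. Subdivide it until the squares of the edge lengths sum to less than $2^{-j}$, and list the vertices of all these loops in order.

Let $\mathbf e_1,\dots,\mathbf e_g$ be the standard basis of $\RR^g$. Let $U_k$ be the $g\times(g-d)$ matrix with the orthonormal columns
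\[
\cos\theta_k^b\,\mathbf e_{2b-1}+\sin\theta_k^b\,\mathbf e_{2b}\quad(1\leq b\leq d),
\qquad \mathbf e_{2d+1},\dots,\mathbf e_g.
\]
The orthogonal projection $\Pi_k=U_kU_k^T$ is tridiagonal, with entries in $[0,1]$.

For $n\geq3$ put $h_n=(\log n)^{1/4}$ and $a_n=\lceil n(\log n)^{5/4}\rceil$. Define $q_3=1$ and $q_{n+1}=a_nq_n$. Then $a_{n+1}\sim a_n$, $h_{n+1}\sim h_n\to\infty$, and
\begin{equation}\label{Eq:growth}
\sum_n\frac1{a_n}<\infty,\qquad\sum_{n\text{ even}}\frac{h_n}{a_n}=\infty,\qquad h_n^2=o(\log a_n).
\end{equation}
Divide the integers $n\geq3$ into consecutive finite intervals $J_1,J_2,\dots$ so that the product of $1-h_n/a_n$ over the even $n\in J_k$ is at most $2^{-k}$. For $n\in J_k$ write $\theta(n)=\theta_k$ and $U(n)=U_k$, and set
\[
B_n=\begin{cases}I-\frac{h_n}{a_n}(I-\Pi_k)&n\text{ even},\\ I&n\text{ odd}.\end{cases}
\]
For odd $n$ let $N_n=a_nI$. For even $n$ let $N_n$ be obtained from $a_nB_n$ by replacing each entry $x$ on the three central diagonals by $\lfloor x\rfloor+1$. Thus $N_n=a_nB_n+O(1)$ is a symmetric tridiagonal integer matrix. We study the recurrence
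\begin{equation}\label{Eq:rec}
x_{n+1}=N_nx_n+x_{n-1},\qquad x_n\in\RR^g.
\end{equation}
Any two consecutive terms can be prescribed, and they determine the solution. Let $\mathbf 1$ denote a vector of ones, and put $r_n=U(n)\mathbf 1$. Its entries satisfy $r_n^i\emul1$ and $r_{n+1}^i\sim r_n^i$.

\begin{lemma}\label{Lem:rec}
For each solution $x$ of \eqref{Eq:rec} there is $\kappa(x)\in\RR^{g-d}$ with
\[
x_n/q_n=U(n)\kappa(x)+o(1),
\]
and the linear map $\kappa$ is onto. There are solutions $V_n$ and $(-1)^nH_n$ with
\begin{equation}\label{Eq:HV}
V_n^i\sim r_n^i\,q_n,\qquad H_n^i\sim r_n^i/q_{n+1}\qquad(1\leq i\leq g).
\end{equation}
\end{lemma}

\begin{proof}
We use the familiar fact that successive projections onto slowly turning subspaces lose almost no length. We have $\|B_n\|\leq1$ and $B_nU(n)=U(n)$. The matrices $B_n$ with $n\in J_k$ commute, and their product is $\Pi_k+O(2^{-k})$. Since $U_k^TU_{k\pm1}=I+O(|\theta_k-\theta_{k\pm1}|^2)$, this product sends $U_{k\pm1}$ to
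\[
U_k+O(2^{-k}+|\theta_k-\theta_{k\pm1}|^2).
\]
These errors are summable by \eqref{Eq:squares}, and later factors do not enlarge them. A product over only part of $J_k$ fixes $U_k$, so it sends $U_{k\pm1}$ to $U_k+o(1)$. Hence
\begin{equation}\label{Eq:products}
B_{n'}\cdots B_nU(n)=U(n')+o(1),\qquad B_n\cdots B_{n'}U(n')=U(n)+o(1).
\end{equation}
Here and in the rest of the proof, $o(1)$ is as $n\to\infty$, uniformly in $n'\geq n$.

For $y_n=x_n/q_n$ the recurrence reads
\[
y_{n+1}=B_ny_n+O\big((|y_n|+|y_{n-1}|)/a_n\big).
\]
Since $\sum1/a_n<\infty$, we get $|y_{n'}|\lmul|y_n|+|y_{n-1}|$, and then
\begin{equation}\label{Eq:perturb}
y_{n'+1}=B_{n'}\cdots B_ny_n+o(1)(|y_n|+|y_{n-1}|).
\end{equation}
Take $n=\min J_k$ and $\kappa_k=U_k^Ty_n$. The factors from $J_k$ reduce $y_n-U_k\kappa_k$ to size $O(2^{-k})$. So \eqref{Eq:products} and \eqref{Eq:perturb} give $y_{n'+1}=U(n')\kappa_k+o(1)$ for all $n'>\max J_k$. Thus $\kappa_k$ is a Cauchy sequence. As $U(n'+1)-U(n')\to0$, its limit is the required $\kappa(x)$.

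For a fixed vector $\mathbf e$, the solution with $y_{n-1}=0$ and $y_n=U(n)\mathbf e$ has $\kappa=\mathbf e+o(1)$, by the same two formulas. So the image of $\kappa$ is dense, and $\kappa$ is onto. Choose $V$ with $\kappa(V)=\mathbf 1$.

Finally, $(-1)^nH_n$ is a solution exactly when $\tilde y_n=q_{n+1}H_n$ satisfies
\[
\tilde y_{n-1}=\frac{N_n}{a_n}\tilde y_n+\frac{\tilde y_{n+1}}{a_na_{n+1}}
=B_n\tilde y_n+O\big((|\tilde y_n|+|\tilde y_{n+1}|)/a_n\big).
\]
Solve this backwards from $\tilde y_{n'+1}=0$ and $\tilde y_{n'}=r_{n'}$. As above, the terms with $n\leq n'$ are uniformly bounded, and the second formula in \eqref{Eq:products} gives $\tilde y_n=r_n+o(1)$. A subsequential limit as $n'\to\infty$ defines $H$.
\end{proof}

\subsection{Setup of the flat surface}\label{ss:surface}
Suppose we are given vectors $v^1,\dots,v^g$ in the open first quadrant of $\RR^2$, and vectors $u^1,\dots,u^g,w^1,\dots,w^{g-1}$ in the open second quadrant. Put $w^0=w^g=0$. Let $E^i$ be the flat torus with periods $v^i$ and $w^{i-1}+w^i+u^i$. Tile it by stacking the parallelograms spanned by $v^i$ and, in this order, $w^{i-1}$, $w^i$ and $u^i$, omitting the degenerate ones. Slit $E^i$ along the arc formed by the edges $w^{i-1}$ and $w^i$, and glue $E^j$ to $E^{j+1}$ crosswise along $w^j$. The result is a translation surface tiled by $3g-2$ parallelograms with $g$ vertices, so it has genus $g$.

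The midlines of the parallelograms close up into $3g-1$ curves, which we call the \emph{core curves}:
\begin{itemize}
\item $\alpha^i$ crosses the edge $u^i$;
\item $\beta^i$ crosses the edges $v^i$ of $E^i$;
\item $\zeta^j$ crosses the two edges $w^j$.
\end{itemize}
The curve $\beta^i$ meets each of $\alpha^i,\zeta^{i-1},\zeta^i$ once, and there are no other intersections. The parallelograms along a core curve $\tau$ form an annulus $A(\tau)$. The edges that $\tau$ crosses have a common vector, denoted $\rung(\tau)$. With the upward orientation, the holonomies are
\[
\hol(\alpha^i)=v^i,\qquad\hol(\beta^i)=w^{i-1}+w^i+u^i,\qquad\hol(\zeta^j)=v^j+v^{j+1}.
\]
The curves $\alpha^i,\beta^i$ form a symplectic basis of homology, with $\langle\alpha^i,\beta^i\rangle=1$, and $[\zeta^j]=[\alpha^j]+[\alpha^{j+1}]$.

The universal cover of $A(\tau)$ is the plane strip between a polygonal line $L$ of period $\hol(\tau)$ and its translate $L+\rung(\tau)$. Let $m$ be a positive integer such that $\rung(\tau)+m\hol(\tau)$ lies in the same open quadrant as $\rung(\tau)$. Segments with this new vector sweep out the same strip, and they join the same points of the surface. So replacing $\rung(\tau)$ by $\rung(\tau)+m\hol(\tau)$ gives a new tiling, of the same kind, of the same translation surface. We call this \emph{retiling $m$ times along $\tau$}. It changes the core curves by a power of $D_\tau$.

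We now choose the vectors. Put
\[
v_n^i=\big((-1)^nH_n^i,\,V_n^i\big),\qquad c_n^j=(N_n)_{j,j+1},\qquad m_n^i=(N_n)_{ii}-c_n^{i-1}-c_n^i,
\]
with $c_n^0=c_n^g=0$. For $1\leq j<g$ we have $c_n^j=0$ when $n$ is odd, and $1\leq c_n^j\leq h_n+1$ when $n$ is even. Fix a large even $n_0$, so that $H_n^i,V_n^i,m_n^i>0$ for $n\geq n_0$. For such $n$ we always use the convention
\[
\{n,n+1\}=\{l,l'\},\qquad l\text{ even},\quad l'\text{ odd}.
\]
Define
\begin{align*}
w_n^j&=\Big(-\sum_{k>n}c_k^j(H_k^j+H_k^{j+1}),\ \sum_{n_0\leq k\leq n}c_k^j(V_k^j+V_k^{j+1})\Big),\\
u_n^i&=v_{l'}^i-w_n^{i-1}-w_n^i.
\end{align*}
By \eqref{Eq:HV}, the two sums are dominated by the terms $k=l'+1$ and $k=l'-1$ respectively. Therefore, for all $i$ and $1\leq j<g$,
\begin{equation}\label{Eq:w}
\frac1{a_n}\ \lmul\ \frac{\text{either coordinate of }w_n^j}{\text{the same coordinate of }v_{l'}^i}\ \lmul\ \frac{h_n}{a_n}.
\end{equation}
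The constants do not depend on $n_0$. So for large $n_0$, every $u_n^i$ lies in the open second quadrant. We call the tiled surface given by $v_l^i,u_n^i,w_n^j$ \emph{stage $n$}.

\begin{lemma}\label{Lem:stages}
All stages are tilings of one translation surface $X_0$, and its vertical foliation $\nu$ has no saddle connections. In particular $\nu$ is arational.
\end{lemma}

\begin{proof}
If $n$ is even, stages $n-1$ and $n$ have the same vectors $v^i=v_n^i$, and \eqref{Eq:rec} gives
\[
w_n^j=w_{n-1}^j+c_n^j(v_n^j+v_n^{j+1}),\qquad u_n^i=u_{n-1}^i+m_n^iv_n^i.
\]
So stage $n$ is obtained by retiling $c_n^j$ times along each $\zeta^j$ and $m_n^i$ times along each $\alpha^i$. If $n$ is odd, the vectors $u^i,w^j$ are unchanged and $v_{n+1}^i=v_{n-1}^i+a_nv_n^i$. This is retiling $a_n$ times along each $\beta^i$.

An upward vertical segment starting at a vertex enters a parallelogram at its lowest corner. Before it leaves that parallelogram, its length reaches the smallest vertical coordinate of a rung. This lower bound tends to infinity with $n$, so there is no vertical saddle connection.
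\end{proof}

Denote the upward oriented curves $\alpha^i$ and $\beta^i$ of stage $n$ by $\alpha_l^i$ and $\alpha_{l'}^i$. By the proof above, this notation is consistent between stages, and the homology classes $[\alpha_n^i]$ satisfy \eqref{Eq:rec}. Hence
\begin{equation}\label{Eq:iso}
\gamma\longmapsto x(\gamma),\qquad x_n^i(\gamma)=\langle\gamma,\alpha_n^i\rangle,
\end{equation}
is an isomorphism from $H_1(S;\RR)$ to the space of solutions of \eqref{Eq:rec}.

\subsection*{Test curves}
Now orient the core curves from left to right. This reverses the $\beta^i$ only. Given integer weights $z(\tau)\geq0$, take $z(\tau)$ parallel copies of each core curve $\tau$ and smooth all crossings according to the orientations. We obtain a multicurve $\gamma(z)$ that crosses $\nu$ everywhere from left to right.

The multicurve $\gamma(z)$ crosses $A(\tau)$ in $\sum_{\tau'}\I(\tau,\tau')z(\tau')$ strands, all in the same direction. If there are any strands, the copies of $\tau$ shift them cyclically by $z(\tau)$ places. After retiling $m$ times along $\tau$, an old rung is homotopic to a new rung followed by $m$ turns along $\tau$, all traversed from left to right. So the same multicurve is described in the new tiling by changing the single weight
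\begin{equation}\label{Eq:weights}
z(\tau)\longmapsto z(\tau)+m\sum_{\tau'}\I(\tau,\tau')z(\tau').
\end{equation}

The \emph{test curves} are the $2g$ curves $\alpha^i,\beta^i$ of stage $n_0$, oriented from left to right. Fix a test curve $\gamma$ and write $x=x(\gamma)$. By \eqref{Eq:weights}, at each stage $n$ we have $\gamma=\gamma(z)$ for weights $z$ that are all positive once $n$ is large. Computing algebraic intersections gives
\[
z(\beta^i)=x_l^i,\qquad z(\alpha^i)+z(\zeta^{i-1})+z(\zeta^i)=x_{l'}^i,
\]
where $z(\zeta^0)=z(\zeta^g)=0$. By \eqref{Eq:weights} and Lemma~\ref{Lem:rec},
\begin{equation}\label{Eq:zeta}
z(\zeta^j)=\sum_{n_0<k\leq n}c_k^j(x_k^j+x_k^{j+1})\lmul h_nq_{l'-1}=o(q_{l'}).
\end{equation}
The numbers $y_n^i=x_n^i/q_n$ are bounded, and $y_{n+1}^i-y_n^i\to0$. It follows that
\begin{equation}\label{Eq:ab}
z(\alpha^i)=(y_n^i+o(1))\,q_{l'},\qquad z(\beta^i)=(y_n^i+o(1))\,q_l.
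\end{equation}
Let $\gamma^i$ be the multicurve obtained by keeping only these two weights. It lies in the slit torus $E^i$ of stage $n$.

\subsection{Time and length estimates}\label{ss:lengths}
We begin with a uniform comparison between a torus with a small hole and a punctured torus.

\begin{lemma}\label{Lem:hole}
Let $E$ be a flat torus whose shortest closed geodesic has length $1$. Let $O_r$ be the closed disc of radius $r$ about a point of $E$, and let $E^*$ be $E$ punctured at that point. Suppose that $Y=E\smallsetminus O_\delta$ is conformally embedded in a closed surface $X$ of genus at least two. Then
\[
\Hyp_X(\lambda)/\Hyp_{E^*}(\lambda)\to1\qquad(\delta\to0),
\]
uniformly in $E$, $X$ and the nonseparating curve $\lambda\subset Y$.
\end{lemma}

\begin{proof}
Let $X'$ be either $X$ or $E^*$. Let $\mathcal N\subset X'$ be the collar, or the cusp neighborhood, in the homotopy class of the circles $\sigma_r=\partial O_r$. For $\sqrt\delta\leq r\leq1/4$, the circle $\sigma_r$ is central in the annulus $2r^2<|z|<1/2$. By (H2), its length in $X'$ is at most $\pi^2/\log(1/(2r))$. A loop of this class that is short enough lies in $\mathcal N$, and its distance to $X'\smallsetminus\mathcal N$ tends to infinity as its length tends to zero. Fix a universal $r_0\leq1/4$ with $\sigma_{r_0}\subset\mathcal N$, and assume $\delta<r_0^2$.

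A closed flat geodesic of length $1$ tangent to $\sigma_{r_0}$ stays at distance at least $r_0/2$ from $O_\delta$. By (H1) its hyperbolic length is at most $4/r_0$. It is nonseparating, so it is not contained in $\mathcal N$. Thus every point of $\sigma_{r_0}$ is within a bounded distance of $X'\smallsetminus\mathcal N$. It follows that the distance from $\sigma_{r_0}$ to $\sigma_{\sqrt\delta}$ is at least some $R(\delta)$ that tends to infinity as $\delta\to0$.

By (H3), both $\rho_X$ and $\rho_{E^*}$ lie between $\tanh(R(\delta)/2)\rho_Y$ and $\rho_Y$ on $E\smallsetminus O_{r_0}$. By (H4) the geodesic of $\lambda$ in $X'$ avoids $\mathcal N$, hence $\sigma_{r_0}$, and so it lies in $E\smallsetminus O_{r_0}$. Measuring each of the two geodesics in the other metric proves the lemma.
\end{proof}

Let $X_t$ be the ray determined by the translation surface $X_0$, and put
\[
t_n=\tfrac12\log(q_nq_{n+1}).
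\]
For $t\in[t_n,t_{n+1}]$ we use stage $n$, and we measure all vectors on $X_t$. We abbreviate
\[
a=a_n,\qquad h=h_n,\qquad s=|t-t_l|,
\]
so that $1\leq e^s\lmul a$. By \eqref{Eq:HV}, for $k=n,n+1$,
\begin{equation}\label{Eq:model}
v_k^i=r_n^i\,\bar v_k+o(|\bar v_k|),\qquad\text{where }\ \bar v_k=\big((-1)^ke^t/q_{k+1},\ e^{-t}q_k\big).
\end{equation}
The vectors $\bar v_n$ and $\bar v_{n+1}$ lie in adjacent quadrants. The first has absolute slope at most $1$, and the second has absolute slope at least $1$. So the angle between them lies in $[\pi/4,3\pi/4]$. Using \eqref{Eq:w} as well, we get
\begin{equation}\label{Eq:sizes}
|v_l^i|\emul\frac{e^s}{\sqrt a},\qquad|u_n^i|\emul|v_{l'}^i|\emul\frac{\sqrt a}{e^s},\qquad
\frac{1}{e^s\sqrt a}\lmul|w_n^j|\lmul\frac{h}{e^s\sqrt a}.
\end{equation}
If $e^s\leq h$, then $v_{l'}^i$ makes an angle $O(h^2/a^2)$ with a coordinate half-axis. By \eqref{Eq:w}, the $u_n^i$ and $w_n^j$ make angles $O(h^3/a^2)$ with the same half-axis. Hence
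\begin{equation}\label{Eq:angles}
\text{if $e^s\leq h$, all $u_n^i$ and $w_n^j$ make an angle $o(1)$ with $\bar v_{l'}$.}
\end{equation}

\begin{lemma}\label{Lem:split}
For each test curve $\gamma$ and all large $t$,
\[
\Big|\Hyp_t(\gamma)-\sum_i\Hyp_t(\gamma^i)\Big|\lmul h\,q_{l'-1}\,e^s.
\]
\end{lemma}

\begin{proof}
At time $t_l$, the two parallelograms of $A(\zeta^j)$ have angles bounded away from $0$ and $\pi$, by \eqref{Eq:angles}. So $A(\zeta^j)$ is uniformly quasiconformal to a right cylinder of height $|w_n^j|$ and circumference $|v_l^j|+|v_l^{j+1}|$. By \eqref{Eq:sizes} its modulus is bounded below, and so $\Ext_{t_l}(\zeta^j)\lmul1$. Then (H5) gives $\Ext_t(\zeta^j)\lmul e^{2s}$ and $\Hyp_t(\zeta^j)\lmul e^s$.

Each of the multicurves $\gamma$ and $\bigcup_i\gamma^i$ is obtained from the other by cutting along every $\zeta^j$ and shifting the strands by $\pm z(\zeta^j)$ places. Both are in minimal position with the $\zeta^j$, because their crossings with $\zeta^j$ all have the same sign. The operation can therefore be performed on geodesic representatives, joining the strands by arcs of $\zeta^j$. A shift by one place uses each arc of $\zeta^j$ between consecutive strands once. So the two lengths differ by at most $\sum_jz(\zeta^j)\Hyp_t(\zeta^j)$, and \eqref{Eq:zeta} finishes the proof.
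\end{proof}

\begin{lemma}\label{Lem:length}
There is a positive function $F$ such that, for each test curve $\gamma$ and $t\in[t_n,t_{n+1}]$,
\[
\frac{\Hyp_t(\gamma)}{F(t)}=\sum_{i=1}^g y_n^i+o(1)\qquad(t\to\infty).
\]
\end{lemma}

\begin{proof}
We define $F$ separately in two cases. In each case we show that $\Hyp_t(\gamma^i)=(y_n^i+o(1))F(t)$, and that the error in Lemma~\ref{Lem:split} is $o(F(t))$.

\smallskip\noindent\emph{Case 1: $e^s>h$.}
Let $\|\cdot\|$ be the length norm of the once-punctured torus with periods $\bar v_l,\bar v_{l'}$, and set
\[
F(t)=\|q_{l'}\bar v_l-q_l\bar v_{l'}\|.
\]
This torus is uniformly quasiconformal to the rectangular torus with the same side lengths. The norm of a rectangular torus is invariant under changing the sign of either coordinate. So by (H5),
\begin{equation}\label{Eq:F}
F(t)\emul q_{l'}\|\bar v_l\|+q_l\|\bar v_{l'}\|.
\end{equation}

By \eqref{Eq:sizes}, the length of the slit of $E^i$, divided by that of the shortest closed geodesic of $E^i$, is $O(he^{-2s}+h/a)=o(1)$. So Lemma~\ref{Lem:hole} applies to $E^i$ and $X_t$. By \eqref{Eq:model}, the affine map from $E^i$ to the torus with periods $\bar v_l,\bar v_{l'}$ is $(1+o(1))$-quasiconformal. The components of $\gamma^i$ all have positive horizontal holonomy, so they are nonseparating, parallel and equally oriented. Using \eqref{Eq:ab} and \eqref{Eq:F}, we obtain
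\[
\Hyp_t(\gamma^i)\sim\|z(\alpha^i)\bar v_l-z(\beta^i)\bar v_{l'}\|=(y_n^i+o(1))F(t).
\]

To control the error, we claim that
\begin{equation}\label{Eq:claim}
a\|\bar v_l\|+\|\bar v_{l'}\|\gmul e^s\sqrt{\log a}.
\end{equation}
Put $R=e^{2s}/a$. The classes $\bar v_l$ and $\bar v_{l'}$ have extremal lengths comparable to $R$ and $1/R$. If $R\leq1$, then (H5) gives $\|\bar v_l\|\emul R$ and (H4) gives $\|\bar v_{l'}\|\gmul1+\log(1/R)$. The left side of \eqref{Eq:claim} is then
\[
\gmul e^{2s}+\log a-2s\gmul e^{2s}+\log a\geq e^s\sqrt{\log a}.
\]
If $R\geq1$, the same reasoning gives $\|\bar v_l\|\gmul2+\log R$. The function $(2+\log R)/\sqrt R$ decreases on $[1,\infty)$, and $R\lmul a$. Therefore
\[
a\|\bar v_l\|\gmul e^s\sqrt a\ \frac{2+\log R}{\sqrt R}\gmul e^s\log a.
\]
This proves \eqref{Eq:claim}. Since $q_{l'}\sim aq_{l'-1}$ and $q_l\geq q_{l'-1}$, it follows from \eqref{Eq:F} that $F(t)\gmul q_{l'-1}e^s\sqrt{\log a}$. By \eqref{Eq:growth}, the error in Lemma~\ref{Lem:split} is $o(F(t))$.

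\smallskip\noindent\emph{Case 2: $e^s\leq h$.}
Set $F(t)=2q_l\log a$. The error in Lemma~\ref{Lem:split} is $O(h^2q_l)=o(F(t))$. By \eqref{Eq:sizes} and \eqref{Eq:angles}, $A(\alpha^i)$ is a flat cylinder of modulus $M\emul ae^{-2s}$. So $\log M\sim\log a$ and $\Hyp_t(\alpha^i)\lmul h^2/a$. The multicurve $\gamma^i$ crosses $\alpha^i$ exactly $z(\beta^i)$ times, always in the same direction. By (H4),
\begin{equation}\label{Eq:lower}
\Hyp_t(\gamma^i)\geq(2-o(1))\,z(\beta^i)\log a.
\end{equation}

For the opposite inequality we estimate $\Hyp_t(\beta^i)$. By \eqref{Eq:angles}, the edges bounding the strip that covers $A(\beta^i)$ are nearly parallel, and they make a definite angle with $v_l^i$. So the midline $\beta^i$ stays at distance $\gmul|v_l^i|$ from the boundary of the strip. Let $A'$ be the part of $A(\alpha^i)$ at distance at least $|v_l^i|$ from its boundary. The part of $\beta^i$ outside $A'$ has flat length $O(h|v_l^i|)$, hence hyperbolic length $O(h)$ by (H1). The part inside $A'$ winds $O(M)$ times around the cylinder. Fixing its endpoints, homotope it to two perpendicular segments joined by an arc of the central circle. By (H2) the result has length at most $2\log M+O(1)$. Thus $\Hyp_t(\beta^i)\leq(2+o(1))\log a$.

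Since $z(\alpha^i)\lmul aq_l$, we conclude that
\begin{align*}
\Hyp_t(\gamma^i)&\leq z(\beta^i)\Hyp_t(\beta^i)+z(\alpha^i)\Hyp_t(\alpha^i)\\
&\leq(2+o(1))\,z(\beta^i)\log a+O(h^2q_l).
\end{align*}
Together with \eqref{Eq:lower} and \eqref{Eq:ab}, this gives $\Hyp_t(\gamma^i)=(y_n^i+o(1))F(t)$.
\end{proof}

\subsection{The limit set}\label{ss:limit}

\begin{proof}[Proof of Theorem~\ref{Thm:K}]
Through \eqref{Eq:iso}, regard the components $\kappa^1,\dots,\kappa^{g-d}$ of $\kappa$ as classes in $H^1(S;\RR)$. They are linearly independent, because $\kappa$ is onto. For $\mathbf p\in\RR^d$ put
\[
\omega_{\mathbf p}=\sum_{b=1}^dp^b\kappa^b+\sum_{b=d+1}^{g-d}\kappa^b.
\]
The second sum is nonempty since $g\geq2d+1$. So $\mathbf p\mapsto[\omega_{\mathbf p}]$ is a projective embedding of $\RR^d$ in $\mathbb PH^1(S;\RR)$. The column sums of $U(n)$ are the coordinates of $\Psi(\theta(n))$, followed by ones. Hence Lemmas~\ref{Lem:rec} and \ref{Lem:length} give, for each test curve $\gamma$,
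\begin{equation}\label{Eq:final}
\Hyp_t(\gamma)/F(t)=\omega_{\Psi(\theta(n))}(\gamma)+o(1),\qquad t\in[t_n,t_{n+1}].
\end{equation}
The set of accumulation points of $\Psi(\theta(n))$ is $K$.

By Lemma~\ref{Lem:stages} and \eqref{Eq:Z}, the limit set $\Lambda$ lies in the simplex $Z(\nu)$ of transverse measures on the vertical foliation. Each such measure $\mu$ defines a class $\omega(\mu)\in H^1(S;\RR)$, by counting crossings from left to right positively. The linear map $\mu\mapsto\omega(\mu)$ is injective \cite{Kat}. Indeed, if two measures have the same class, their difference integrates to a continuous function that is constant on leaves, hence constant by minimality. A test curve crosses the foliation only from left to right, so
\[
\omega(\mu)(\gamma)=\I(\mu,\gamma)>0.
\]
Thus $[\mu]\mapsto[\omega(\mu)]$ is a projective embedding of $Z(\nu)$.

Consider a sequence of times tending to infinity along which $X_t\to[\mu]$ and $\Psi(\theta(n))\to\mathbf p$. The test curves form a basis of homology, and both $\omega(\mu)$ and $\omega_{\mathbf p}$ are nonzero. So \eqref{Eq:final} gives $[\omega(\mu)]=[\omega_{\mathbf p}]$. By compactness, every $[\mu]\in\Lambda$ and every $\mathbf p\in K$ arises from such a sequence. The two projective embeddings therefore send $\Lambda$ and $K$ onto the same set.
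\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:top}]
A limit set is a continuum in the sphere $\PMF(S)$, so it is finite-dimensional. Conversely, a continuum of dimension $m$ embeds in $\RR^{2m+1}$ by the Menger--N\"obeling theorem \cite[Chapter V]{HW}. Theorem~\ref{Thm:K} then realizes it in every genus $g\geq4m+3$.
\end{proof}

\begin{thebibliography}{BLMR20}

\bibitem[Bon88]{Bon} F.~Bonahon, \emph{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988), 139--162.

\bibitem[BLMR20]{BLMR} J.~Brock, C.~Leininger, B.~Modami and K.~Rafi, \emph{Limit sets of Teichm\"uller geodesics with minimal nonuniquely ergodic vertical foliation, II}, J. Reine Angew. Math. 758 (2020), 1--66.

\bibitem[Bus92]{Bus} P.~Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[CMW19]{CMW} J.~Chaika, H.~Masur and M.~Wolf, \emph{Limits in $\PMF$ of Teichm\"uller geodesics}, J. Reine Angew. Math. 747 (2019), 1--44.

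\bibitem[FM12]{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[FLP79]{FLP} A.~Fathi, F.~Laudenbach and V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem[Gab09]{Gab} D.~Gabai, \emph{Almost filling laminations and the connectivity of ending lamination space}, Geom. Topol. 13 (2009), 1017--1041.

\bibitem[GM91]{GM} F.~Gardiner and H.~Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991), 209--237.

\bibitem[HM79]{HM} J.~Hubbard and H.~Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979), 221--274.

\bibitem[HW41]{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension theory}, Princeton University Press, 1941.

\bibitem[Kat73]{Kat} A.~Katok, \emph{Invariant measures of flows on orientable surfaces}, Dokl. Akad. Nauk SSSR 211 (1973), 775--778.

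\bibitem[LLR18]{LLR} C.~Leininger, A.~Lenzhen and K.~Rafi, \emph{Limit sets of Teichm\"uller geodesics with minimal non-uniquely ergodic vertical foliation}, J. Reine Angew. Math. 737 (2018), 1--32.

\bibitem[Len08]{Len} A.~Lenzhen, \emph{Teichm\"uller geodesics that do not have a limit in $\PMF$}, Geom. Topol. 12 (2008), 177--197.

\bibitem[Len25]{Len25} A.~Lenzhen, \emph{Teichm\"uller disks with small limit sets in $\PMF$}, arXiv:2510.00286.

\bibitem[LM10]{LM} A.~Lenzhen and H.~Masur, \emph{Criteria for the divergence of pairs of Teichm\"uller geodesics}, Geom. Dedicata 144 (2010), 191--210.

\bibitem[LMR18]{LMR} A.~Lenzhen, B.~Modami and K.~Rafi, \emph{Teichm\"uller geodesics with $d$-dimensional limit sets}, J. Mod. Dyn. 12 (2018), 261--283.

\bibitem[Lev83]{Lev} G.~Levitt, \emph{Feuilletages des surfaces}, thesis, Universit\'e Paris VII, 1983.

\bibitem[Mas85]{Mskt} B.~Maskit, \emph{Comparison of hyperbolic and extremal lengths}, Ann. Acad. Sci. Fenn. Ser. A I Math. 10 (1985), 381--386.

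\bibitem[Mas82]{Mas} H.~Masur, \emph{Two boundaries of Teichm\"uller space}, Duke Math. J. 49 (1982), 183--190.

\bibitem[MR95]{MR} G.~McShane and I.~Rivin, \emph{A norm on homology of surfaces and counting simple geodesics}, Internat. Math. Res. Notices (1995), no.~2, 61--69.

\bibitem[Mou17]{Mou} S.~Mousley, \emph{Exotic limit sets of Teichm\"uller geodesics in the HHS boundary}, arXiv:1704.08645.

\bibitem[Pen88]{Pen} R.~Penner, \emph{A construction of pseudo-Anosov homeomorphisms}, Trans. Amer. Math. Soc. 310 (1988), 179--197.

\bibitem[Wol79]{Wol} S.~Wolpert, \emph{The length spectra as moduli for compact Riemann surfaces}, Ann. of Math. 109 (1979), 323--351.

\end{thebibliography}
\end{document}
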